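\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Minimal area metrics and the vertices of\\ open-closed string field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zwiebach defined the vertices of closed and open-closed string field theory
by means of the conformal metric of least area in which nontrivial closed
curves have length at least $2\pi$ and nontrivial open curves have length at
least $\pi$. Outside special cases, it has been an assumption that this
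metric exists and has the properties the theory needs. We prove this for
every stable Riemann surface, of any genus and with any boundary and
punctures. The metric is unique, of Sobolev class $W^{1,2}$, exactly flat
near the punctures, and compatible with sewing. It follows that Zwiebach's
Feynman diagrams produce every surface exactly once, and that the boundary of
each vertex consists of sewn lower vertices. This is the geometric master
equation, whose tree level part underlies open-closed homotopy algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we solve the minimal area problem on which Zwiebach based
closed and open-closed string field theory \cite{Z1,Z2,Z3}.

The homotopy algebras of string field theory come from a geometric
construction. In each moduli space of Riemann surfaces one chooses a compact
region, the \emph{vertex}, and one equips its surfaces with local coordinates
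at the punctures. Joining vertices by flat tubes and strips should produce
every Riemann surface exactly once. The boundary of a vertex then consists of
lower vertices sewn together. For spheres and disks, this relation leads to
$L_\infty$-algebras, $A_\infty$-algebras and the open-closed homotopy
algebras (OCHAs) of Kajiura and Stasheff \cite{KS1,KS2}. For all surfaces, it
leads to the Batalin--Vilkovisky master equation and to quantum OCHAs
\cite{Z3,MS}.

Zwiebach proposed to obtain all the vertices from a single variational
principle. On a given surface, minimize the area among conformal metrics in
which nontrivial closed curves have length at least $2\pi$ and nontrivial
open curves have length at least $\pi$. The minimizer should be a flat
half-infinite tube or strip near each puncture, which supplies the local
coordinates. The vertices should consist of the surfaces that contain no
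long internal tube or strip.

On punctured spheres, and hence on disks, the minimizer comes from a
Jenkins--Strebel differential \cite{St,Z1}. In higher genus, bands of
shortest geodesics can cross, and quadratic differentials no longer solve the
problem. Ranganathan \cite{Ra} and Wolf and Zwiebach \cite{WZ} obtained
flatness and sewing results, assuming that a sufficiently regular minimizer
exists. Headrick and Zwiebach \cite{HZ1,HZ2} reformulated the problem as a
pair of dual convex programs and solved examples numerically. For closed
surfaces the problem is the conformal isosystolic problem
\cite{Gr,Ba,Ca}. The general theory of extremal length \cite{Fu,ADS} provides
a minimizer on a compact surface, but only as an $L^2$ class, for which the
length of an individual curve has no meaning. Costello and Zwiebach
\cite{CZ} recorded the existence question as open and used hyperbolic metrics
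to construct other vertices; see \cite{Ch} for the open-closed case. Vertices
also exist up to homotopy by obstruction theory \cite{Co,HVZ}. As far as we
know, Zwiebach's original problem has remained unsolved.

We show that his proposal is correct for all stable surfaces. The minimizer
exists, is unique, and satisfies the length conditions on \emph{every}
rectifiable curve. It is flat near the punctures and varies continuously with
the surface (Theorem \ref{thm:main}). The resulting Feynman diagrams cover
each moduli space exactly once, and the vertices satisfy the geometric master
equation (Theorem \ref{thm:decomp}). No regularity is assumed.

In section \ref{sec:problem} we state the problem and describe its solutions
by measures on the space of closed curves. This description goes back to
Beurling's criterion \cite{Ah} and was developed in \cite{Ba,CJS,ADS}.

In section \ref{sec:reg} we construct such a measure and prove that the
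metric has a derivative in $L^2$. The idea is to average the second variation
of length over the measure, much as in E.~Hopf's theorem on conjugate points
\cite{EH}, but with finite differences. This estimate turns the $L^2$ class
into an actual metric.

In section \ref{sec:tubes} we prove that a homotopy class of mass greater
than $2\pi$ fills a flat tube which no other class enters. The two functions
used there are the calibrations and the dual variables of \cite{HZ1}.

In section \ref{sec:sew} we deduce the decomposition of the moduli spaces.
Once the tubes are available, the sewing argument is that of \cite{Z2,WZ}. We
end by identifying the tree level faces with the trees that define an OCHA.

We do not prove that the metric is continuous or piecewise smooth outside the
tubes, nor that it depends smoothly on the moduli. Our vertices are
topological objects, as in the singular chain formulation of \cite{Co}.

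\section{Minimal area metrics}
\label{sec:problem}

\subsection{The minimal area problem}

\begin{defn}[Stable surface]
A \emph{surface} $\Sigma$ is a compact connected Riemann surface, possibly
with boundary, from which $n$ interior points (\emph{closed punctures}) and
$m$ boundary points (\emph{open punctures}) have been removed. Its
\emph{double} $D\Sigma$ is the union of $\Sigma$ and its mirror image along
$\partial\Sigma$. We write $\tau$ for the reflection of $D\Sigma$. The
surface is \emph{stable} if the components of $D\Sigma$ have negative Euler
characteristic.
\end{defn}

A \emph{metric} is a conformal length element $\sigma(z)|dz|$, where $\sigma$
is Borel with values in $[0,\infty]$. We write $\ell_\sigma(\gamma)$ for the
length of a rectifiable curve and $\int\sigma^2$ for the area. A loop is
\emph{essential} if it is not contractible in $\Sigma$. Thus a small loop
around a closed puncture is essential.

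\begin{defn}[Admissible metric and reduced area]
A metric is \emph{admissible} if every essential rectifiable loop has length
at least $2\pi$, and every rectifiable arc with ends on $\partial\Sigma$ has
length at least $\pi$ unless it is homotopic, relative to its ends, into
$\partial\Sigma$. Fix local coordinates $z_j$ at the punctures, real on the
boundary at the open ones. Let $\Sigma_T$ be the complement of the sets
$|z_j|<e^{-T}$. The \emph{reduced area} of an admissible metric is
\[
 \cA(\sigma)=\lim_{T\to\infty}
 \Big(\int_{\Sigma_T}\sigma^2-(2n+m)\pi T\Big)\in(-\infty,\infty] .
\]
\end{defn}

The limit exists because the expression is nondecreasing for large $T$, by
the Cauchy--Schwarz inequality on the curves $|z_j|=\mathrm{const}$.

\begin{defn}[Tubes and legs]
A \emph{ring of height $h$} is a conformally embedded copy of
$(0,h)\times\R/2\pi\Z$, with coordinates $(s,\theta)$ and $0<h\le\infty$. It
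is a \emph{tube} for the metric $\rho$ if $\rho=|ds+i\,d\theta|$ on it. Its
\emph{circles} are the curves $s=\mathrm{const}$. A \emph{strip} is defined in
the same way from $(0,h)\times[0,\pi]$, with its two sides on
$\partial\Sigma$. A \emph{leg} is a maximal tube or strip of infinite height
which is a punctured neighborhood of a puncture.
\end{defn}

A leg gives a local coordinate $w=e^{-s-i\theta}$. At a closed puncture it is
defined up to rotation.

\begin{thm}[Minimal area theorem]
\label{thm:main}
Every stable surface $\Sigma$ has an admissible metric $\rho$ of finite
reduced area such that
\begin{equation}
 \cA(\sigma)\ \ge\ \cA(\rho)+\int_\Sigma(\sigma-\rho)^2
 \label{eq:min}
\end{equation}
for every admissible $\sigma$. In particular the minimizer is unique almost
everywhere. It does not depend on the $z_j$, and it has the following
properties.
\begin{enumerate}
\item It belongs to $W^{1,2}_\loc$ up to the boundary, and its lengths are
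computed from its Lebesgue values. Outside a finite set it is locally bounded
below by positive constants. Its distance function is complete and induces
the topology of $\Sigma$.
\item Every puncture has a unique leg.
\item The metric, as an element of $L^2_\loc$, and the leg coordinates, up to
rotation, depend continuously on the point of Teichm\"uller space.
\end{enumerate}
\end{thm}

The proof is completed in subsection \ref{ssec:unique}.

\subsection{The doubling description}

The open-closed problem is the closed problem on the double, as Zwiebach
observed \cite{Z3}. We include a proof that applies to Borel metrics.

\begin{lem}
\label{lem:double}
A metric on $\Sigma$ is admissible if and only if its $\tau$-invariant
extension to $D\Sigma$ is admissible.
\end{lem}

\begin{proof}
We may assume $\partial\Sigma\ne\emptyset$. In the hyperbolic plane covering
$D\Sigma$, the preimage of $\partial\Sigma$ consists of disjoint geodesics,
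which we call walls. They cut the plane into chambers, each a universal cover
of $\Sigma$ or of its mirror image. The dual graph is a bipartite tree. An arc
in $\Sigma$ is nontrivial exactly when its lift joins two different walls.

Suppose the extension is admissible. An essential loop of $\Sigma$ is
essential in $D\Sigma$. The double of a nontrivial arc represents a product of
two different reflections, so it is essential. Hence the metric on $\Sigma$ is
admissible.

For the converse, let $\gamma$ be an essential loop in $D\Sigma$, with deck
transformation $g$. The folding map $D\Sigma\to\Sigma$ preserves lengths. If
$g$ preserves a chamber, then $\gamma$ folds to an essential loop. Otherwise
$g$ translates the tree along an axis by an even amount $k\ge2$. Cut the
lift of $\gamma$ at the first times at which it meets the successive walls of
this axis. One period is cut into $k$ arcs, each of which folds to a
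nontrivial arc. In both cases $\gamma$ has length at least $2\pi$.
\end{proof}

Extension doubles the reduced area. If Theorem \ref{thm:main} holds for
$D\Sigma$, the minimizer is $\tau$-invariant by uniqueness, and it restricts
to the minimizer on $\Sigma$. The reflection permutes the legs, which are
disjoint by Theorem \ref{thm:tube} below. So the leg at a closed puncture
misses the boundary, and the leg at an open puncture is cut into two strips.
\emph{Until section \ref{sec:sew} we therefore assume that $\Sigma$ is stable
and has no boundary.}

\subsection{The measure description}

Fix a smooth Riemannian metric $G$ in the conformal class, with length and
area elements $dl$ and $dA$, and regard metrics as functions. Let $\Gamma$ be
the set of essential Lipschitz loops, with the topology of uniform
convergence. Reparametrizing the loops affects none of the notions below.

\begin{defn}[Plan]
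A Borel measure $\nu$ on $\Gamma$ is a \emph{plan} if there is a function
$b_\nu\in L^2_\loc$, its \emph{density}, such that
\[
 \int_\Gamma\ell_f(\gamma)\,d\nu(\gamma)=\int_\Sigma f\,b_\nu\,dA
 \qquad\text{for all Borel } f\ge0 .
\]
\end{defn}

The density transforms as a conformal metric. The essential loops in a compact
set have $G$-length bounded below, so they have finite mass. Hence plans are
$\sigma$-finite. We use two facts of Fuglede \cite{Fu}.
\begin{itemize}
\item[(P1)] A set of area zero has length zero along $\nu$-almost every loop.
\item[(P2)] A continuous function $u\in W^{1,2}_\loc$ is absolutely continuous
along $\nu$-almost every loop, with derivative $du(\dot\gamma)$.
\end{itemize}
The first is immediate. For the second, choose on a given compact set smooth
functions $u_k\to u$ uniformly with $\sum\|\nabla(u_k-u)\|_2<\infty$. Then
$\sum|\nabla(u_k-u)|$ is integrable along almost every loop in that set. Both
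facts hold equally for the lifts of the loops to a covering surface.

Let $e$ denote the unit tangent vector of a loop. By disintegration there are
probability measures on the unit tangent circles, with averages
$\la\ \ra$, such that
\begin{equation}
 \int d\nu(\gamma)\int_\gamma F(\gamma,e)\,dl=\int_\Sigma\la F\ra\,b_\nu\,dA .
 \label{eq:dir}
\end{equation}

\begin{defn}[Extremal pair]
Let $Y$ be $\Sigma$ or a compact subsurface. An \emph{extremal pair}
$(\rho,\mu)$ on $Y$ consists of a plan $\mu$ carried by the loops in $Y$ and
its density $\rho=b_\mu$, subject to the following conditions.
\begin{itemize}
\item[(E1)] $\ell_\rho(\gamma)=2\pi$ for $\mu$-almost every $\gamma$.
\item[(E2)] For every plan $\nu$ carried by the loops in $Y$, we have
$\ell_\rho(\gamma)\ge2\pi$ for $\nu$-almost every $\gamma$.
\end{itemize}
\end{defn}

To verify (E2), it suffices to show that $\int\rho\,b_\nu\ge2\pi\nu(\Gamma)$
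for plans carried by loops in a compact set. One then applies this to the
restriction of such a plan to $\{\ell_\rho<2\pi\}$.

\begin{lem}[Mass bound]
\label{lem:mass}
Let $(\rho,\mu)$ be extremal. If $\ell_\sigma\ge1$ on a Borel set
$B\subset\Gamma$, then $\mu(B)\le2\pi\int\sigma^2$. In particular, the loops
which cross a ring of height $L$ have mass at most $4\pi^2/L$. Moreover, for
Borel $K\subset\Sigma$,
\begin{equation}
 \int_K\rho^2\le2\pi\,\mu\{\gamma:\gamma\text{ meets }K\} .
 \label{eq:area}
\end{equation}
\end{lem}

\begin{proof}
We may assume $\mu(B)<\infty$. Let $b\le\rho$ be the density of $\mu|_B$. By
(E1), $\int b^2\le\int b\rho=2\pi\mu(B)$. Therefore
$\mu(B)\le\int\sigma b\le\|\sigma\|_2\,(2\pi\mu(B))^{1/2}$. For a ring, take
$\sigma=|ds+i\,d\theta|/L$ on the ring and $0$ elsewhere. Finally,
$\int_K\rho^2$ is the $\mu$-integral of the $\rho$-length of the part of the
loop in $K$.
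\end{proof}

An essential loop must leave every coordinate disk. So the loops which meet a
disk of radius $r$ about a given point have mass $O(1/\log(1/r))$, and those
which meet a compact set have finite mass. A loop which meets a compact set
and goes far towards a puncture crosses a tall ring, so these loops have small
mass. All these bounds are independent of the extremal pair.

\section{Existence and regularity}
\label{sec:reg}

\subsection{Compact subsurfaces}

\begin{lem}
\label{lem:exist}
Every compact subsurface $Y$ carries an extremal pair.
\end{lem}

\begin{proof}
We maximize $J(\mu)=4\pi\mu(\Gamma)-\int b_\mu^2$ over the plans on $Y$. There
are positive constants with
\[
 c\,\mu(\Gamma)\le\int\ell_1\,d\mu=\int b_\mu\,dA\le C\|b_\mu\|_2 .
\]
So $J$ is bounded above, and these quantities are bounded along a maximizing
sequence $\mu_k$. Parametrize the loops at constant speed. The essential loops
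in $Y$ with a given Lipschitz bound form a compact set, so the sequence is
tight. Pass to a subsequence such that $\mu_k\to\mu$ weakly and
$b_{\mu_k}\to\beta$ weakly in $L^2$. For continuous $f\ge0$, the function
$\ell_f$ is lower semicontinuous. Hence $\mu$ is a plan with $b_\mu\le\beta$,
and it maximizes $J$.

Put $\rho=b_\mu$. Differentiating $J(\mu+t\nu)$ at $t=0^+$ gives
$\int\rho\,b_\nu\ge2\pi\nu(\Gamma)$, which is (E2). Differentiating $J(t\mu)$
at $t=1$ gives $\int\ell_\rho\,d\mu=2\pi\mu(\Gamma)$. Together with (E2) for
$\nu=\mu$, this gives (E1).
\end{proof}

\subsection{The Sobolev estimate}

\begin{lem}[Regularity]
\label{lem:sob}
Let $(\rho,\mu)$ be extremal on $Y$. Let $v$ be a smooth vector field with
compact support $K$ in the interior of $Y$, and let $\Psi_t$ be its flow. Then
for small $t$
\[
 \|\rho\circ\Psi_t-\rho\|_2\le C\,|t|\,\|\rho\|_{L^2(K)} ,
\]
where $C$ depends only on $v$ and on bounds for $G$, its inverse and its
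derivatives near $K$. Hence $\rho\in W^{1,2}_\loc$ in the interior of $Y$.
\end{lem}

\begin{proof}
Put $\rho_t=\rho\circ\Psi_t$, $\delta_t=\rho_t-\rho$ and
$N=\|\rho\|_{L^2(K)}$. The image of $\mu$ under $\Psi_t$ is a plan. By (E1)
and (E2),
\begin{equation}
 \ell_\rho(\Psi_t\gamma)\ge\ell_\rho(\gamma)
 \quad\text{for $\mu$-almost every }\gamma .
 \label{eq:var}
\end{equation}
The two curves agree outside $K$. Integrating with (\ref{eq:dir}), we get
\[
 \int_K\big(\rho_t\,\la|D\Psi_t\,e|\ra-\rho\big)\,\rho\,dA\ge0 .
\]
Now $\la|D\Psi_t\,e|\ra=1+ta+O(t^2)$, where $a$ is a bounded function
independent of $t$. Adding the inequalities for $t$ and $-t$ gives
\[
 \int_K\rho\,(\delta_t+\delta_{-t})
 +t\int_K a\rho\,(\delta_t-\delta_{-t})\ge-Ct^2N^2 .
\]
On the other hand,
\[
 2\int_K\rho\,(\delta_t+\delta_{-t})
 =\int_K(\rho_t^2+\rho_{-t}^2-2\rho^2)-\|\delta_t\|_2^2-\|\delta_{-t}\|_2^2 .
\]
The integral on the right is $O(t^2)N^2$, because the Jacobians of $\Psi_t$
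and $\Psi_{-t}$ add up to $2+O(t^2)$. Thus
\[
 \|\delta_t\|_2^2+\|\delta_{-t}\|_2^2
 \le C|t|N\big(\|\delta_t\|_2+\|\delta_{-t}\|_2\big)+Ct^2N^2 ,
\]
which proves the estimate. Taking $v$ equal to a coordinate vector field near
a given point bounds the difference quotients of $\rho$ in $L^2$.
\end{proof}

\subsection{Compactness}

The next lemma gives both existence on punctured surfaces and continuity in
the moduli.

\begin{lem}[Compactness]
\label{lem:cpt}
Let $G_k\to G$ smoothly on compact sets. Let $Y_k$ be equal to $\Sigma$, or
let them be compact subsurfaces exhausting $\Sigma$. Let $(\rho_k,\mu_k)$ be
extremal on $Y_k$ for $G_k$, with loops parametrized at constant $G$-speed.
Then there is an extremal pair $(\rho,\mu)$ on $\Sigma$ such that, along a
subsequence, $\rho_k\to\rho$ in $L^2_\loc$ and
$\int\chi\,d\mu_k\to\int\chi\,d\mu$. Here $\chi$ is any bounded continuous
function on $\Gamma$ which vanishes on the loops missing some compact set.
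\end{lem}

\begin{proof}
The bounds which follow Lemma \ref{lem:mass} hold uniformly for large $k$. By
(\ref{eq:area}), Lemma \ref{lem:sob} and Rellich's theorem, a subsequence of
the $\rho_k$ converges in $L^2_\loc$. The loops meeting a compact set have
bounded mass, and all but a small mass of them lie in a larger compact set.
There the argument of Lemma \ref{lem:exist} gives tightness. A diagonal
subsequence therefore has a limit $\mu$ in the stated sense.

Let $\nu$ be a plan carried by loops in a compact set. Its density for $G_k$
is at most $(1+o(1))\,b_\nu$. So (E2) for $\rho_k$ gives
$\int\rho\,b_\nu\ge2\pi\nu(\Gamma)$ in the limit. This is (E2) for $\rho$.

Let $0\le\chi\le1$ be continuous, equal to $1$ on the loops in a large compact
set $K'$, and supported on the loops in a larger one. Let $\beta_k\le\rho_k$
be the density of $\chi\mu_k$, and let $\beta\le\rho$ be a weak limit. Lower
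semicontinuity gives $b_{\chi\mu}\le\beta$. By (E1) for $\mu_k$, the strong
convergence of $\rho_k$, and (E2) for $\rho$,
\[
 \int\rho\beta=2\pi\int\chi\,d\mu\le\int\rho\,b_{\chi\mu}\le\int\rho\beta .
\]
So $b_{\chi\mu}=\beta$, and $\ell_\rho=2\pi$ almost everywhere for $\chi\mu$.
For a fixed compact set $K$, we have
\[
 \int_K(\rho_k-\beta_k)^2\le\int_K\rho_k(\rho_k-\beta_k)
 \le2\pi\,\mu_k\{\gamma\text{ meets }K,\ \gamma\not\subset K'\} ,
\]
with areas taken for $G_k$. The right side is small when $K'$ is large.
Letting $\chi$ increase to $1$, we obtain $b_\mu=\rho$ and (E1).
\end{proof}

\begin{cor}
$\Sigma$ carries an extremal pair.
\end{cor}

\subsection{The lengths of all curves}

Fix an extremal pair $(\rho,\mu)$ on $\Sigma$. From now on $\rho(x)$ denotes
the Lebesgue value of $\rho$ at $x$, and $0$ where this does not exist. By
the Sobolev embedding, $\rho\in L^q_\loc$ for all $q<\infty$.

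\begin{lem}
\label{lem:upper}
Let $u$ be a continuous Sobolev function on an open subset of a covering of
$\Sigma$, with $|\nabla u|\le\rho$ almost everywhere. Then
$|u(y)-u(x)|\le\ell_\rho(c)$ for every rectifiable path $c$ from $x$ to $y$
in that subset.
\end{lem}

\begin{proof}
The statement is local, so we work in a conformal chart. Apply the theorems
on Lebesgue points and capacity \cite[\S4.7, \S4.8]{EG} to
$\rho\in W^{1,7/4}_\loc$. They give a set $Z$ of zero $\frac12$-dimensional
Hausdorff measure such that, for $x\notin Z$, the mean of $|\rho-\rho(x)|^4$
on small disks about $x$ tends to $0$. Since $u\in W^{1,4}_\loc$, it is
H\"older continuous with exponent $\frac12$. Thus $u(Z)$ has measure zero.

Let $x\notin Z$. The functions $(u(x+r\,\cdot)-u(x))/r$ are bounded in
$W^{1,4}$ of the unit disk, hence precompact in the uniform norm. Every limit
as $r\to0$ has gradient at most $\rho(x)$. Therefore
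\[
 \limsup_{y\to x}\frac{|u(y)-u(x)|}{|y-x|}\le\rho(x) .
\]
Parametrize $c$ by arc length and let $E=\{t:c(t)\notin Z\}$. Splitting $E$
according to the values of $\rho\circ c$ shows that $u(c(E))$ has measure at
most $\int_E\rho\circ c$. The sets $u(c(E))$ and $u(Z)$ together cover the
interval between the two end values of $u$.
\end{proof}

Let $\widetilde\Sigma$ be the universal cover.

\begin{lem}
\label{lem:adm}
The metric $\rho$ is admissible.
\end{lem}

\begin{proof}
Let $\gamma$ be an essential rectifiable loop, and let $\Omega$ be a connected
relatively compact neighborhood of it. Choose compactly supported vector
fields $v_1,\dots,v_N$ which span the tangent planes on $\overline\Omega$. Let
$\Psi^y$ be the time one flow of $\sum y_iv_i$. For small $y\in\R^N$ and
$x\in\overline\Omega$, the map $y\mapsto\Psi^y(x)$ is a submersion. With a
smooth approximate identity $\eta_\epsilon$ on $\R^N$, put
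\[
 \rho_\epsilon(x)=\int\rho(\Psi^yx)\,\|D\Psi^y(x)\|\,\eta_\epsilon(y)\,dy .
\]
This function is bounded on $\Omega$, and it tends to $\rho$ in $L^4(\Omega)$.
Let $c$ be any essential Lipschitz loop in $\Omega$. By the submersion
property, the loops $\Psi^yc$, distributed by $\eta_\epsilon(y)\,dy$, form a
plan with bounded density. So (E2) gives $\ell_{\rho_\epsilon}(c)\ge2\pi$.

Lift $\gamma$ to a path from $x_0$ to $x_1$ in a component of the preimage of
$\Omega$ in $\widetilde\Sigma$. Let $u_\epsilon$ be the
$\rho_\epsilon$-distance from $x_0$ within that component. Then
$|\nabla u_\epsilon|\le\rho_\epsilon$, $u_\epsilon(x_0)=0$ and
$u_\epsilon(x_1)\ge2\pi$. The $u_\epsilon$ are bounded in $W^{1,4}_\loc$, so
they have a locally uniform limit $u$ with $|\nabla u|\le\rho$. Lemma
\ref{lem:upper} gives $\ell_\rho(\gamma)\ge u(x_1)-u(x_0)\ge2\pi$.
\end{proof}

Let $d(x,y)$ be the infimum of the $\rho$-lengths of rectifiable paths from
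$x$ to $y$ in $\widetilde\Sigma$. Averaging over broken segments and using
$\rho\in L^4_\loc$ gives $d(x,y)\le C|x-y|^{1/2}$ locally. A function which is
$1$-Lipschitz for $d$ is therefore continuous. Restricting it to lines shows
that it is a Sobolev function with gradient at most $\rho$. We call an
essential loop of length $2\pi$ a \emph{systole}.

\begin{lem}[Calibrations]
\label{lem:cal}
Almost every loop of $\mu$ is a simple systole. Every subarc of a lift of a
systole to $\widetilde\Sigma$ realizes the distance between its ends. For each
deck transformation $g\ne1$ there is a function $\theta_g$ on
$\widetilde\Sigma$ which is $1$-Lipschitz for $d$ and satisfies
$\theta_g(gx)=\theta_g(x)+2\pi$.
\end{lem}

\begin{proof}
Along almost every loop we have $\rho>0$ almost everywhere, since $\rho$ is
the density of $\mu$. A self-intersection splits a systole into two loops. One
of them is essential, so the other has $\rho$-length zero and is constant.
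This proves the first statement, up to parametrization.

Next we claim that $d(x,g^kx)\ge2\pi|k|$. The quotient
$\widetilde\Sigma/\la g\ra$ is an annulus. By the chord theorem of H.~Hopf
\cite{HH}, a loop in an annulus with winding number $k$, $|k|\ge2$, has a
subloop with winding number $\pm1$. This subloop has length at least $2\pi$,
and the rest has winding number at least $|k|-1$ in absolute value. By
induction on $j$, every loop with $|k|\ge j$ has length at least $2\pi j$.

The second statement follows, because $k$ periods of a lifted systole have
length $2\pi k$. For the third, put
$\theta_g(x)=\inf_{k\in\Z}\big(d(x,g^kx_0)+2\pi k\big)$. By the claim, this is
at least $-d(x,x_0)$.
\end{proof}

Consider a lift of a systole whose period is $g$. Along one period $\theta_g$
increases by $2\pi$, so it increases at unit rate along the whole lift. By
(P2), for almost every loop of $\mu$ and every such lift,
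\begin{equation}
 e=\nabla\theta_g/\rho\qquad\text{almost everywhere along the lift.}
 \label{eq:tangent}
\end{equation}

\subsection{Positivity}

The following argument uses the ladder of Fourier modes of a geodesic flow,
as in \cite{GK}.

\begin{lem}[Positivity]
\label{lem:pos}
For some even $m\ge2$ there is a nonzero holomorphic $m$-differential $\Phi$
on $\Sigma$ with $|\Phi|\le\rho^m$.
\end{lem}

\begin{proof}
Work in a conformal chart with its Euclidean metric, and regard $e$ as a
complex number. Put $F_m=\rho^m\la\bar e^{\,m}\ra$ for even $m\ge0$. Then
$F_m\,dz^m$ is independent of the chart, and $|F_m|\le\rho^m$.

We first derive the geodesic equation. Integrate (\ref{eq:var}) over an
arbitrary Borel set of loops, divide by $t$, and let $t\to0^\pm$. This is
legitimate because $\rho\in W^{1,2}_\loc$. Using a countable dense set of
vector fields, we find that almost every loop satisfies
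\[
 \int_\gamma\big(v\cdot\nabla\rho+\rho\,e\cdot D_ev\big)\,dl=0
\]
for all $v$ supported in the chart. Choose a topological disk which the simple
loop $\gamma$ meets in a single crosscut. On this arc, put
$H=\rho e-\int\nabla\rho\,dl$. Integration by parts shows that, for each real
component $H_j$, the vector measure $H_j\,e\,dl$ has zero divergence in the
disk. It is therefore the rotated gradient of a function which is constant on
each side of the arc. So $H_j$ is constant. Thus $p=\rho e$ is absolutely
continuous along $\gamma$, and $dp/dl=\nabla\rho=2\bar\partial\rho$.

Let $\psi$ be a test function and let $m\ge0$ be even. The derivative of
$\psi\,\bar p^{\,m+1}$ integrates to zero along almost every loop. By
(\ref{eq:dir}),
\[
 \int F_{m+2}\,\bar\partial\psi
 =-\int F_m\big(\rho^2\,\partial\psi+2(m+1)\,\psi\rho\,\partial\rho\big) .
\]
For $m=0$ the right side is $-\int\partial(\rho^2\psi)=0$. It also vanishes if
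$F_m=0$. Hence the first of $F_2,F_4,\dots$ which does not vanish identically
is holomorphic.

If they all vanished, the distribution of $e^2$ would be uniform on the circle
at almost every point with $\rho>0$. Such points have positive area, since
$\rho$ is admissible. But by (\ref{eq:tangent}) this distribution is carried
by a countable set, with at most one point for each deck transformation.
\end{proof}

\section{The tube theorem and uniqueness}
\label{sec:tubes}

\subsection{Tubes}

Let $\alpha$ be the free homotopy class of an unoriented simple essential
loop. We call $\alpha$ \emph{peripheral} if it surrounds a puncture. Let
$\Gamma_\alpha$ be the set of loops in this class, and put
$h_\alpha=\mu(\Gamma_\alpha)$.

\begin{thm}[Tube theorem]
\label{thm:tube}
Let $(\rho,\mu)$ be an extremal pair on $\Sigma$.
\begin{enumerate}
\item If there is a ring of height $L$ in the class $\alpha$, then
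$h_\alpha\ge L-8\pi$. The mass $h_\alpha$ is infinite exactly when $\alpha$ is
peripheral.
\item If $h_\alpha>2\pi$, there is a tube $T_\alpha$ of height $h_\alpha$ with
the following property. Up to $\mu$-null sets, the loops which meet
$T_\alpha$, the loops in $\Gamma_\alpha$, and the circles of $T_\alpha$ are the
same, and they are distributed by $ds$. If $\alpha$ is peripheral, $T_\alpha$
is a punctured neighborhood of the puncture.
\item The $T_\alpha$ are disjoint, and every tube of height greater than
$2\pi$ lies in one of them.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $A'$ be the part $2\pi\le s\le L-2\pi$ of the ring. Admissibility and
the Cauchy--Schwarz inequality give $\int_{A'}\rho^2\ge2\pi(L-4\pi)$. A simple
essential loop meeting $A'$ either lies in the ring, and then belongs to
$\Gamma_\alpha$, or crosses one of two rings of height $2\pi$. The latter
loops have mass at most $4\pi$ by Lemma \ref{lem:mass}. Now (\ref{eq:area})
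gives $L-4\pi\le h_\alpha+4\pi$. A peripheral class contains rings of every
height. The loops of any other class all meet a fixed compact set, so they
have finite mass.

\medskip
(2) Put $h=h_\alpha$. We argue in four steps.

\emph{Step 1: the height function.} Let $g$ represent $\alpha$, and let
$\widehat\Sigma=\widetilde\Sigma/\la g\ra$. This is an open annulus, whose ends
we call $-$ and $+$. If $\alpha$ is peripheral, let $+$ be the end at the
puncture. The function $\theta=\theta_g$ descends to a map
$\widehat\Sigma\to\R/2\pi\Z$.

A simple loop $c\in\Gamma_\alpha$ has exactly one closed lift $\hat c$, since
$\la g\ra$ is its own normalizer. Every other lift of a simple essential loop
is a properly embedded line; we call these lifts \emph{lines}. Let $\hat\rho$
be the density of the closed lifts. Then
\begin{equation}
 \sum_{\hat x\mapsto x}\hat\rho(\hat x)\le\rho(x)\quad\text{almost everywhere.}
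 \label{eq:sum}
\end{equation}
Define
\[
 \varphi(x)=\mu\{c\in\Gamma_\alpha:\ x\text{ lies strictly on the $+$ side of }
 \hat c\} .
\]
The loops whose closed lifts do not lie in a given neighborhood of the $+$ end
have finite mass. Indeed, either $h<\infty$, or these loops all meet a compact
subset of $\Sigma$. Hence $\varphi$ is finite, and it tends to $0$ at the $-$
end and to $h$ at the $+$ end. It is continuous, because the loops meeting a
small disk have small mass.

The gradient of the indicator function of the $+$ side of $\hat c$ is the unit
normal times arc length. Integrating over $c$ and using (\ref{eq:tangent}), we
obtain
\begin{equation}
 \nabla\varphi=\frac{\hat\rho}{\rho}\,J\nabla\theta ,\qquad
 |\nabla\varphi|=\hat\rho .
 \label{eq:CR}
\end{equation}
Here $J$ is the rotation by a right angle in the appropriate direction, and
the right side is zero where $\rho=0$.

\emph{Step 2: for almost every loop, no line over it joins the two ends.} If
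$\alpha$ is peripheral, no line tends to the $+$ end, since its image is
compact. Otherwise, suppose a line $\lambda$ over $\gamma$ joins the two ends.
It passes at most once through each point of $\widehat\Sigma$. By (P1), (P2)
and (\ref{eq:sum}),
\[
 h\le\int_\lambda\hat\rho\,dl\le\int_\gamma\rho\,dl=2\pi ,
\]
contrary to the hypothesis.

\emph{Step 3: for almost every loop, the lines over it miss
$U=\{0<\varphi<h\}$.} Let $\lambda$ be a line whose two ends go to the $-$
end, and let $x\in\lambda\cap U$. Since $\varphi(x)>0$, there is a systole
$c\in\Gamma_\alpha$ with $x$ strictly on the $+$ side of $\hat c$. So $x$ is
interior to an arc of $\lambda$ whose ends lie on $\hat c$. Lift this arc to
$\widetilde\Sigma$. Its ends $y,z$ lie on the preimage of $\hat c$, a single
curve along which $\theta$ increases at unit rate. Therefore
$d(y,z)=|\theta(y)-\theta(z)|$. By Lemma \ref{lem:cal}, this is also the length
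of the arc. Hence the arc is tangent to $\nabla\theta$ almost everywhere. By
(\ref{eq:CR}), $\varphi$ is constant on it.

If both ends of $\lambda$ go to the $+$ end, the same argument applies. We
then use that $\varphi(x)<h<\infty$ and that the loops through $x$ form a null
set. In either case $\varphi$ is locally constant on $\lambda\cap U$. If this
set were nonempty, continuity would make $\varphi$ equal to a constant in
$(0,h)$ on all of $\lambda$. This contradicts the limits of $\varphi$ at the
ends.

\emph{Step 4: the tube.} By Step 3, $\hat\rho=\rho$ on $U$. Thus
(\ref{eq:CR}) becomes the Cauchy--Riemann equation. After changing the sign of
$\theta$ if necessary, Weyl's lemma shows that
\[
 \varphi+i\theta:\ U\longrightarrow(0,h)\times\R/2\pi\Z
\]
is holomorphic, and $\rho=|d\varphi+i\,d\theta|$ on $U$. This map is proper,
by the limits of $\varphi$. A regular level set of $\varphi$ is homologous to
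the core of $\widehat\Sigma$, so the integral of $d\theta$ over it is $2\pi$.
The map therefore has degree one and is biholomorphic. Since $\hat\rho=\rho>0$
on $U$, inequality (\ref{eq:sum}) shows that $U$ projects injectively to
$\Sigma$. Let $T_\alpha$ be its image.

Almost every loop meeting $T_\alpha$ has a closed lift meeting $U$. The
function $\varphi$ is constant on this lift, so the loop is a circle. The
circles have density $\rho$, so they are distributed by $ds$. If $h<\infty$,
they account for the whole mass of $\Gamma_\alpha$. If $h=\infty$, then $U$ is
a connected neighborhood of the $+$ end. Any other closed lift then has all of
$U$ on its $+$ side. The circles already account for the value of $\varphi$,
so these other lifts have mass zero.

\medskip
(3) Disjointness follows from (2). Let $T$ be a tube of height $H>2\pi$. A
systole is locally shortest, so it is a straight line within $T$. If it is not
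a circle, it crosses all of $T$, which is impossible. So almost every loop
meeting $T$ is a circle of $T$, and these are distributed by $ds$. Their class
$\alpha$ has $h_\alpha\ge H$, and almost every circle of $T$ is a circle of
$T_\alpha$. Two disjoint essential loops on $\Sigma$ bound at most one annulus.
Hence $T\subset T_\alpha$.
\end{proof}

Thus the $T_\alpha$ are exactly the maximal tubes of height greater than
$2\pi$. They, and the numbers $\max(h_\alpha,2\pi)$, are determined by $\rho$
alone, although $\mu$ need not be. The peripheral ones are the legs. We call
the others the \emph{internal tubes}.

\subsection{Minimality and continuity}
\label{ssec:unique}

\begin{lem}
\label{lem:min}
If $(\rho,\mu)$ is an extremal pair on $\Sigma$, then $\cA(\rho)$ is finite and
(\ref{eq:min}) holds. In particular, all extremal pairs have the same metric.
\end{lem}

\begin{proof}
Let $Y$ be obtained from $\Sigma$ by truncating each leg at a circle. By
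Theorem \ref{thm:tube}, the restriction $\mu_Y$ of $\mu$ to the loops in $Y$
has density $\rho$ on $Y$. For admissible $\sigma$,
\[
 \int_Y\sigma\rho=\int\ell_\sigma\,d\mu_Y\ge2\pi\mu_Y(\Gamma)=\int_Y\rho^2 ,
 \qquad\text{so}\qquad
 \int_Y\sigma^2\ge\int_Y\rho^2+\int_Y(\sigma-\rho)^2 .
\]
The leg coordinates satisfy $z_j=c_jw_j(1+O(w_j))$ with $c_j\neq0$. So
$\cA(\rho)$ is finite. Given $\epsilon>0$ and large $T$, truncate the $j$-th leg
at $s=T+\log|c_j|-\epsilon$. Then $Y\subset\Sigma_T$, and
$\Sigma_T\setminus Y$ has $\rho$-area at most $4\pi n\epsilon$. Let
$T\to\infty$ and then $\epsilon\to0$.
\end{proof}

A convergent sequence in Teichm\"uller space can be represented by metrics
$G_k\to G$ on a fixed surface, converging smoothly and equal to $G$ near the
punctures.

\begin{lem}[Continuity]
\label{lem:cont}
For such a sequence, $\rho_k\to\rho$ in $L^2_\loc$. For each nonperipheral
$\alpha$, the numbers $\max(h_\alpha,2\pi)$ converge. After suitable rotations,
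the leg coordinates converge smoothly on compact subsets of the legs, and
uniformly near the punctures.
\end{lem}

\begin{proof}
The proposed limits do not depend on the choice of $\mu$. So it suffices to
argue along a subsequence given by Lemma \ref{lem:cpt}. The first statement
is then part of that lemma. The second follows because $\Gamma_\alpha$ is open
and closed in $\Gamma$, and its loops all meet a fixed compact set.

For the third, consider the height functions $\varphi_k$ of a peripheral
class. The value $\varphi_k(x)$ is the $\mu_k$-mass of a set of loops which
all meet a fixed compact set. Among simple loops, the indicator function of
this set is continuous except at loops through $x$. These form a $\mu$-null
set. Hence $\varphi_k\to\varphi$ pointwise. The convergence is locally uniform,
since the mass bound makes the $\varphi_k$ equicontinuous.

On a compact subset of the leg, $\varphi_k$ is thus eventually positive. It is
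then the coordinate $s$ of the $k$-th leg, and is harmonic for $G_k$. Elliptic
estimates give smooth convergence of $\varphi_k$ and, after adding constants,
of its conjugate. Near the puncture we apply the maximum principle to the
holomorphic functions $w_k-w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take an extremal pair on $\Sigma$. Its metric is admissible by Lemma
\ref{lem:adm} and satisfies (\ref{eq:min}) by Lemma \ref{lem:min}. Property (2)
follows from Theorem \ref{thm:tube}, and (3) from Lemma \ref{lem:cont}.

For (1), use Lemmas \ref{lem:sob} and \ref{lem:pos}. The differential $\Phi$
has finitely many zeros. This is clear if there are no punctures. If there are
punctures, then $|F_2|=\rho^2$ on the legs, so $\Phi=F_2\,dz^2$ and it does not
vanish there. The distance function of $\rho$ is continuous, and it is bounded
below by that of the flat cone metric $|\Phi|^{1/m}$. So it induces the
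topology. It is complete because the legs are infinite. Surfaces with boundary
are covered by Lemma \ref{lem:double}.
\end{proof}

\begin{rem}
For a closed surface of genus at least two, the theorem says that the optimal
systolic ratio in every conformal class is attained by a metric of class
$W^{1,2}$ which is positive outside a finite set.
\end{rem}

\section{Sewing and the decomposition of moduli spaces}
\label{sec:sew}

\subsection{Sewing}

We now allow boundaries again. Every stable surface carries its minimal area
metric.

\begin{defn}[Sewing]
Let $\Sigma'$ be a finite disjoint union of stable surfaces. A \emph{sewing of
height $h$} is one of the following operations.
\begin{itemize}
\item[(c)] Truncate the legs of two closed punctures at $s=h/2$, and glue the
two circles isometrically and compatibly with the orientations. There is a
circle of choices, the \emph{twist}.
\item[(o)] Do the same for two open punctures. There is no twist.
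\item[(b)] Truncate the leg of one closed puncture at $s=h/2$, and keep the
circle as a new boundary component.
\end{itemize}
\end{defn}

On the double, (c) creates two mirror tubes of height $h$, while (o) and (b)
each create one $\tau$-invariant tube of height $h$. In the language of
\cite{Z3}, operation (b) joins a closed string propagator to a boundary state.

\begin{lem}[Sewing and cutting]
\label{lem:sew}
\leavevmode
\begin{enumerate}
\item Let $\Sigma$ be obtained from $\Sigma'$ by a sewing of height
$h\ge2\pi$. Then the induced metric is the minimal area metric of $\Sigma$. The
remaining legs are unchanged. The internal tubes of $D\Sigma$ are those of
$D\Sigma'$, together with the new tubes if $h>2\pi$.
\item Every $\tau$-orbit of internal tubes of $D\Sigma$ arises in this way from
a unique $\Sigma'$ and a unique sewing.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By doubling, it suffices to treat (c) for surfaces without boundary. Let
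$c_0$ be the seam, which is the central circle of the new tube. Consider an
essential loop in $\Sigma$. If it lies in the tube, it has length at least
$2\pi$. If it meets $c_0$ and leaves the tube, it has length at least $h$. If
it misses $c_0$, it is an essential loop of $\Sigma'$. So the induced metric
$\rho$ is admissible.

Take an extremal measure on $\Sigma'$ and discard the circles with $s\ge h/2$
in the two legs. By Theorem \ref{thm:tube}, what remains has density $\rho$.
Its loops are still essential, because neither side of $c_0$ is a disk. We
have thus produced an extremal pair on $\Sigma$, and $\rho$ is minimal by Lemma
\ref{lem:min}. Two classes of $\Sigma'$ become homotopic in $\Sigma$ only if
they surround the two sewn punctures. So the class of $c_0$ has mass $h$, and
the other classes keep their masses. Theorem \ref{thm:tube} gives the
remaining statements.

(2) First let $\Sigma$ have no boundary, and let $T_\alpha$ have height
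$h>2\pi$. Cut it along its central circle and extend the two halves to infinite
tubes. The components of the resulting $\Sigma'$ are stable, since $\alpha$ is
essential and not peripheral. An essential loop of $\Sigma'$ either lies in an
extended tube, or reaches $s=h/2$ and leaves that tube, or is an essential loop
of $\Sigma$. In each case it has length at least $2\pi$. The loops of $\mu$,
together with the new circles distributed by $ds$, give an extremal pair on
$\Sigma'$. A loop of $\mu$ which surrounds a new puncture lies in
$\Gamma_\alpha$. Hence the extended half tubes are exactly the new legs, and
sewing them with height $h$ gives back $\Sigma$. The seam must be the central
circle, which proves uniqueness.

In general, we cut $D\Sigma$ along the whole $\tau$-orbit. A tube disjoint from
its mirror image misses $\partial\Sigma$, and we get (c). On an invariant tube,
$\tau$ is an isometric involution which reverses orientation. Up to rotating
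$\theta$, it sends $(s,\theta)$ to one of
\[
 (s,-\theta),\qquad (h-s,\theta),\qquad (h-s,\theta+\pi) .
\]
The first two cases give (o) and (b). In the third the tube has no fixed
points, so it lies in one half of $D\Sigma$ and cannot be invariant.
\end{proof}

\subsection{The decomposition theorem}

\begin{defn}[String vertices]
Fix a \emph{stub length} $\Lambda\ge\pi$. A stable surface is a \emph{vertex
surface} if its double has no internal tube of height greater than
$2\Lambda$. We write $\cV$ for the set of vertex surfaces in the union of all
the moduli spaces. We equip them with the local coordinates $z=e^\Lambda w$,
where $w$ is the leg coordinate.
\end{defn}

For closed strings and $\Lambda=\pi$ these are the vertices of \cite{Z2}. In
these coordinates, sewing is the usual plumbing $z_1z_2=q$ with
$|q|=e^{2\Lambda-h}$. Thus $h-2\Lambda$ is the length of the propagator.

Let $\{\cV,\cV\}_c$ and $\{\cV,\cV\}_o$ be the sets of surfaces obtained by
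joining two vertex surfaces by a sewing (c) or (o) of height $2\Lambda$. Let
$\Delta_c\cV$, $\Delta_o\cV$ and $B\cV$ be obtained by applying one sewing (c),
(o) or (b) of height $2\Lambda$ to a single vertex surface.

\begin{thm}[Decomposition theorem]
\label{thm:decomp}
Let $\Lambda\ge\pi$.
\begin{enumerate}
\item Every stable surface is obtained from a disjoint union of vertex surfaces
by finitely many sewings of heights greater than $2\Lambda$. The seams, and
hence the vertex surfaces and the sewing parameters, are unique.
\item In each moduli space $\cV$ is compact, and its frontier is
\begin{equation}
 \partial\cV=\{\cV,\cV\}_c\cup\{\cV,\cV\}_o\cup\Delta_c\cV\cup\Delta_o\cV\cup B\cV .
 \label{eq:master}
\end{equation}
\item If $\Lambda>\pi$, the preimage of $\cV$ in each Teichm\"uller space is a
topological manifold with corners. A surface lies in a corner of codimension
$k$ exactly when its double has $k$ orbits of internal tubes of height
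$2\Lambda$. In particular, the faces in (\ref{eq:master}) overlap only in
codimension two.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The internal tubes are disjoint and pairwise nonhomotopic, so there are
finitely many. Cut those of height greater than $2\Lambda$. By Lemma
\ref{lem:sew}, the pieces are vertex surfaces. By the same lemma, the sewings
in any presentation as in (1) create exactly these tubes.

(2) The set $\cV$ is closed by Lemma \ref{lem:cont}. By Theorem
\ref{thm:tube}(1), the double of a vertex surface has no essential
nonperipheral ring of height greater than $2\Lambda+8\pi$. By the collar lemma,
its closed hyperbolic geodesics have length bounded below. Mumford's criterion
\cite{Mu} now gives compactness.

A surface on the right side of (\ref{eq:master}) lies in $\cV$ by Lemma
\ref{lem:sew}. It leaves $\cV$ when the height of the sewing is increased, so
it lies in the frontier.

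Conversely, let $\Sigma\in\cV$ be a limit of surfaces $\Sigma_k\notin\cV$. A
tube of height greater than $2\pi$ bounds the hyperbolic length of its class
from above. So only finitely many classes carry internal tubes near a given
point of Teichm\"uller space. Passing to a subsequence, we may assume that the
decompositions (1) of the $\Sigma_k$ use the same classes. Their heights tend
to $2\Lambda$ by Lemma \ref{lem:cont}. By compactness, we may also assume that
their pieces and twists converge. Sewing is continuous, again by Lemma
\ref{lem:cont}. So $\Sigma$ is obtained from vertex surfaces by at least one
sewing, with all heights equal to $2\Lambda$. Performing all but one of these
sewings produces vertex surfaces, and (\ref{eq:master}) follows.

(3) Let $\Sigma\in\cV$ have $k$ orbits of internal tubes of height
$2\Lambda>2\pi$, and cut along them. Let the pieces vary in their Teichm\"uller
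spaces, and choose the phases of their leg coordinates continuously. Let the
$k$ heights and the twists vary in small open intervals. Sewing gives a
continuous map from this parameter space to the Teichm\"uller space of
$\Sigma$. It is injective by Lemma \ref{lem:sew}, since the marked surface
determines its tubes, and therefore the marked pieces and the parameters.

The two spaces have the same dimension. Indeed, (c) raises the dimension of
Teichm\"uller space by two, and (o) and (b) raise it by one. By invariance of
domain, the map is a chart around $\Sigma$. Near $\Sigma$, every other internal
tube has height less than $2\Lambda$, by Lemma \ref{lem:cont} and the
finiteness noted in (2). In this chart $\cV$ is therefore given by the $k$
inequalities $h_1\le2\Lambda,\dots,h_k\le2\Lambda$.
\end{proof}

Statement (1) says that the Feynman diagrams of \cite{Z2,Z3} cover every moduli
space exactly once. Equation (\ref{eq:master}) is the geometric master equation
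of those papers, stated as an identity of spaces. By Lemma \ref{lem:sew} it
also respects the local coordinates at the remaining punctures.

\subsection{The tree description}

We finish by reading off the tree level part of (\ref{eq:master}). Let $l_k$ be
the vertex of spheres with $k+1$ punctures, $k\ge2$. Let $n_{p,q}$ be the
vertex of disks with $p$ closed and $q+1$ open punctures, $2p+q\ge2$. In each
case one puncture is the root, and for a disk it is an open one.

A sphere, or a disk with an open puncture, cannot result from $\Delta_c$,
$\Delta_o$ or $B$. So the faces of $l_k$ are the closed sewings
$l_{k-r+1}\circ l_r$. The faces of $n_{p,q}$ are the closed sewings
$n_{p-r+1,q}\circ l_r$ and the open sewings
$n_{p-r,\,q-s+1}\bullet n_{r,s}$, taken over all distributions of the
punctures. These are the trees which occur in the differential of the OCHA
operad of Kajiura and Stasheff \cite{KS1}.

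For these surfaces the doubles are spheres, and by uniqueness our metrics are
the Jenkins--Strebel metrics of \cite{Z1}. Theorem \ref{thm:decomp} shows that
the variational principle which produces the OCHA relations continues to work
in every genus and with any number of boundary components.

\end{document}
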